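\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A critical equation without perturbation]{A critical equation without perturbation: the converse of Pohozaev's theorem in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the pure critical problem
$$(-\Delta)^su=|u|^{2^*_s-2}u\ \text{ in }\Omega,\qquad u=0\ \text{ in }\RR^n\setminus\Omega,$$
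where $0<s\le1$ and $\Omega$ is a smooth bounded domain. We prove that for $n\ge n_0(s)$ it has infinitely many sign-changing solutions whenever $\Omega$ is not conformally star-shaped. No symmetry and no topological condition is assumed. For the Laplacian this is sharp: in high dimension a nontrivial solution exists exactly when Pohozaev's identity does not forbid it. In particular, every non-contractible domain carries infinitely many solutions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Equations with the critical Sobolev exponent are conformally invariant, and their solvability in a bounded domain depends on its shape. Deciding which shapes admit a solution is one of the oldest questions in the subject; see \cite{Br}. We consider
$$(P)=\left\{\begin{array}{ll}(-\Delta)^su=|u|^{2^*_s-2}u&\text{in }\Omega,\\ u=0&\text{in }\RR^n\setminus\Omega,\end{array}\right.\qquad 2^*_s=\frac{2n}{n-2s},$$
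where $0<s\le1$ and $\Omega\subset\RR^n$ is bounded, connected and smooth, with outer normal $\nu$.

If $\Omega$ is star-shaped, $(P)$ has no nontrivial solution for $s=1$ \cite{Po} and no positive solution for $s<1$ \cite{FW,RS}. This obstruction is the reason for adding lower order terms, as in \cite{BN,ABC} and, for $s<1$, in the work of Barrios, Colorado, Servadei and Soria \cite{BCSS}. Pohozaev's argument also works with the dilation field replaced by any \emph{conformal field}
$$X(x)=a+bx+Ax+|x|^2c-2(c\cdot x)x,\qquad a,c\in\RR^n,\quad b\in\RR,\quad A^T=-A;$$
see Reichel \cite{Re}. We call $\Omega$ \emph{conformally star-shaped} if some conformal field satisfies $X\cdot\nu\ge0$ and $X\cdot\nu\not\equiv0$ on $\partial\Omega$.

Existence has been proved under much stronger assumptions than the failure of this condition. For $s=1$ there is a positive solution in an annulus \cite{KW}, in a domain with a small hole \cite{Co} and, by the theorem of Bahri and Coron \cite{BC}, whenever the reduced homology of $\Omega$ with $\mathbb Z_2$ coefficients is nontrivial. Some special contractible domains are treated in \cite{Da,Di,Pa}. The multiplicity results we know of require symmetry or a small hole or perturbation; see \cite{CW,CP,GMP}. Fractional results of these types are in \cite{SSS,MSS,HS}. To our knowledge it was not known, in any dimension, whether every domain covered by \cite{BC} carries a second pair of solutions.

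We show that in high dimension there is no obstruction other than Pohozaev's.

\begin{theorem}\label{main}
For every $s\in(0,1]$ there is $n_0=n_0(s)$ with the following property. If $n\ge n_0$ and $\Omega\subset\RR^n$ is not conformally star-shaped, then $(P)$ has a sequence of sign-changing solutions whose energies tend to infinity.
\end{theorem}

The number $n_0$ does not depend on $\Omega$. For the Laplacian the existence question is therefore answered completely in these dimensions.

\begin{theorem}\label{iff}
Let $s=1$ and $n\ge n_0(1)$. The following are equivalent:
\begin{enumerate}
\item $(P)$ has a nontrivial solution;
\item $(P)$ has infinitely many sign-changing solutions;
\item $\Omega$ is not conformally star-shaped.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{top}
Let $0<s\le1$ and $n\ge n_0(s)$. If $\Omega$ is not contractible, then $(P)$ has infinitely many sign-changing solutions.
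\end{corollary}

\subsection{Variational formulation of the problem}
We write
$$\alpha=n-2s,\qquad q=2^*_s,\qquad \eta=q-2=\frac{4s}{\alpha},\qquad p=1+\eta,\qquad f(t)=|t|^\eta t.$$
Let $\cH$ be the completion of $C_c^\infty(\RR^n)$ for the multiple $\|u\|$ of $\|(-\Delta)^{s/2}u\|_2$ for which the sharp Sobolev inequality reads $\|u\|_q\le\|u\|$. Let $P$ be the orthogonal projection onto $X_0^s(\Omega)=\{u\in\cH:u=0\text{ outside }\Omega\}$. Define $I$ by $\langle Ir,h\rangle=\int rh$; it is a multiple of the Riesz potential with kernel $|x|^{-\alpha}$. Multiplying $u$ by a constant, we may use the following notion of solution.

\begin{definition}
A solution of $(P)$ is a critical point in $X_0^s(\Omega)$ of $J(u)=\frac12\|u\|^2-\frac1q\|u\|_q^q$. Equivalently, $u=PIf(u)$.
\end{definition}

The M\"obius group acts on $\cH$ preserving $J$. It is also the isometry group of the hyperbolic half-space $\HH=\RR^n\times(0,\infty)$, which parametrizes the Sobolev extremals, or \emph{bubbles}.

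The idea of the proof is to build a solution in $\RR^n$ which is concentrated along an arbitrary curve and is \emph{rigid}: it can be moved only by M\"obius maps. If $\Omega$ is not conformally star-shaped, the curve can be chosen so that every small motion which does not preserve $\Omega$ pushes part of it out of $\Omega$. The boundary repels the solution, which is therefore trapped.

The small parameter is $1/n$. In high dimension, bubbles at a very small hyperbolic distance already interact weakly, and only nearest neighbours matter. Section~\ref{s2} contains the linear theory, uniformly in $n$ and in the number of bubbles. In Section~\ref{s3} we reduce the equation to a system of particles in $\HH$. A row of particles of equal signs acts as a cable and an alternating row acts as a strut. In Section~\ref{s4} we assemble cables and struts into a rigid rod, and in Section~\ref{s5} we trap it.

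Several ideas come from earlier work. Networks of such rows were used for subcritical Schr\"odinger equations in \cite{MPW,AMPW}. Entire solutions of the critical equation made of many bubbles were built, under symmetry, in \cite{dP}. Stiffening a framework by a self-stress is the prestress stability of \cite{CoW}. The splitting into levels in Lemma~\ref{coer} is in the spirit of \cite{DEFFL}.

\section{The linearized operator near a sum of bubbles}\label{s2}
\subsection{Configurations}
For $\xi=(z,\lambda)\in\HH$ let $U_\xi$ be the multiple of $(\lambda/(\lambda^2+|x-z|^2))^{\alpha/2}$ with $\|U_\xi\|=\|U_\xi\|_q=1$. Then $U_\xi=I(U_\xi^p)$, and $m_\xi=U_\xi^q\,dx$ is the stereographic image of the uniform probability on $S^n$. If $Y$ is a spherical harmonic of degree $l$, then
$$\langle U_\xi Y,h\rangle=\mu_l\int U_\xi^pYh,\qquad \mu_0=1,\quad \mu_1=p,\quad \mu_l\ge p\,\frac{n+2+2s}{n+2-2s}\quad(l\ge2);$$
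see \cite{Li,Be}. Derivatives in $\xi$ refer to the hyperbolic metric. The components of $Z_\xi=\nabla_\xi U_\xi$ correspond to $l=1$. They are orthogonal, with squared norm $\gamma\sim n/4$. Also $|\nabla_\xi^kU_\xi|\le(Cn)^kU_\xi$.

Two points at distance $d$, with midpoint $o$, can be moved to $(0,e^{\mp d/2})$. Put $t=\log|x|$ and multiply radial functions by a fixed multiple of $|x|^{\alpha/2}$. Then
\begin{equation}\label{cyl}
U_{1,2}=\cosh^{-\alpha/2}(t\pm\tfrac d2),\quad U_o=\cosh^{-\alpha/2}t,\quad U_1U_2=(\cosh^2\tfrac d2+\sinh^2t)^{-\alpha/2},
\end{equation}
and $\int|h|^qdx$ becomes $c_n\int|h|^qdt$ with $c_n\sim\sqrt{n/2\pi}$. Substituting $\sinh t=\tau\cosh\frac d2$ and using $U_1/U_2\le e^{\alpha d/2}$, we get
\begin{equation}\label{over}
\int(U_1U_2)^{q/2}\le C\cosh^{1-n}\tfrac d2,\qquad \langle U_1,U_2\rangle\le Ce^{sd}\cosh^{1-n}\tfrac d2 .
\end{equation}
We fix the scales
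$$L=n^{-9/20},\qquad M=nL^2=n^{1/10},\qquad w=e^{-M/8},\qquad \eps=w^{1/2}.$$

\begin{definition}
A finite family $\xi$ of points $\xi_j=(z_j,\lambda_j)\in\HH$ with signs $\sigma_j=\pm1$ is \emph{admissible} if:
\begin{itemize}
\item $\frac14\le\lambda_j\le4$, and every ball of radius $R\ge1$ in $\RR^n$ contains at most $n^{10}R^2$ of the $z_j$;
\item for $i\ne j$ the distance $d_{ij}$ satisfies either $d_{ij}\ge1.1L$ or $|d_{ij}/L-1|\le M^{-1/2}$. In the second case $e=\{i,j\}$ is called a \emph{bond}.
\end{itemize}
\end{definition}

We put $U_j=U_{\xi_j}$, $W_j=\sigma_jU_j$, $\omega=\sum U_j$, $\rho_j=1+|x-z_j|$ and $\rho_{ij}=\rho_j(z_i)$, and define $Z_j,m_j$ likewise. The projection onto the span of $U_j$ and $Z_j$ is $\Pi_j$.

Until the end of Section~\ref{s4}, $n$ is large and $o(1)$ refers to $n\to\infty$. Constants may depend on $s$ and on fixed exponents such as $K$, but never on $n$ or on the configuration. We write
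$$a\lesssim b\ \text{ if }\ a\le e^{CM^{3/4}}b,\qquad\qquad a\prec b\ \text{ if }\ a\le e^{-cM}b\ \text{ with }c>0.$$
In particular, powers of $n$ are $\lesssim1$. For fixed $K$ and $R\ge100$,
\begin{equation}\label{tail}
\|\rho_j^KU_j\|_{L^q(\rho_j>R)}\le R^{-n/4}.
\end{equation}
We use \eqref{tail} without comment to insert the weights $\rho_j^K$ in estimates of functions dominated by bubbles.

A function $h$ has \emph{size} $a$ if $|h|\le\sum h_j$ with $\|\rho_j^Kh_j\|_q\lesssim a$ for every fixed $K$. Then $\|\rho_j^{-3}h\|_q\lesssim a$ for every $j$. If in addition $g\ge0$ has size $1$, H\"older's inequality shows that $g^\eta h$ is a sum of terms $r_j$ with $\|\rho_j^Kr_j\|_{q'}\lesssim a$.

Finally, $v$ is \emph{close to} $\xi$ if $|v-\sum W_j|\le\sum h_i$ with $\|\rho_i^{10}h_i\|_q\le w^{1/4}$. Here $i$ may range over any admissible family containing $\xi$.

\subsection{Coercivity}
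The spectral gap at a bubble is of order $\eta\sim4s/n$. The next lemma says that localization costs only $O(n^{-2})$. Let $R_0=n^{100}$.

\begin{lemma}\label{loc}
Let $h\in\cH$.
\begin{itemize}
\item[a)] $\sum_j\|\rho_j^{-2}h\|^2\le Cn^{10}\|h\|^2$.
\item[b)] There are functions $\chi_a$ with $\sum\chi_a^2=1$, $\sum|\nabla\chi_a|^2\le CR_0^{-2}$ and $\sum\|\chi_ah\|^2\le(1+Cn^{-2})\|h\|^2$, such that on the support of $\chi_a$ one has $\rho_{ab}\le n^C\rho_b^2$ for all $b$.
\item[c)] If $\varrho\ge1$ is bounded and $|\nabla\log\varrho|\le K/|x-x_0|$, then $\langle h,\varrho^2h\rangle\ge(1-CK^2n^{-2})\|\varrho h\|^2$.
\end{itemize}
\end{lemma}
\begin{proof}
By interpolation with $L^2$, it suffices to prove a) and b) for $s=1$. Then a) follows from Hardy's inequality
$$\int\frac{k^2}{|x-x_0|^2}\le\frac4{(n-2)^2}\int|\nabla k|^2,$$
applied to $k=\rho_j^{-2}h$, and from $\sum\rho_j^{-4}\le Cn^{10}$.

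For b), let $\varrho_a=1+|x-z_a|/R_0$ and let $\chi^0$ be the vector $(\varrho_a^{-4})$ normalized in $\ell^2$. Put $H=\sum(\chi_a^0)^2(R_0\varrho_a)^{-2}$. Then $|\nabla\chi^0|^2\le16H$, and Hardy's inequality for the functions $\chi_a^0h$ gives
$$\int Hh^2\le Cn^{-2}\Big(\int|\nabla h|^2+16\int Hh^2\Big).$$
So $\int Hh^2\le Cn^{-2}\int|\nabla h|^2$. Let $\chi$ be the normalization of the vector $((\chi_a^0-n^{-200}\varrho_a^{-2})_+)$, whose length is at least $1/2$. Then $|\nabla\chi|^2\le CH$, which gives the two estimates. On the support of $\chi_a$ we have $\varrho_a^{-4}\varrho_b^4\ge n^{-200}\varrho_a^{-2}$, which gives the last assertion.

For c), let $A=-\Delta$ and $\delta=4K^2/(n-2)^2$. Hardy's inequality gives $\int\nabla(\varrho^{-1}k)\cdot\nabla(\varrho k)\ge(1-\delta)\int|\nabla k|^2$, which is the case $s=1$. Taking $k=\varrho(A+t)^{-1}\varrho^{-1}g$, we deduce
$$(g,\varrho(A+t)^{-1}\varrho^{-1}g)_{L^2}\le(g,((1-\delta)A+t)^{-1}g)_{L^2}.$$
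Insert this in $A^s=c_s\int_0^\infty(1-t(A+t)^{-1})t^{s-1}dt$ to get $\langle\varrho^{-1}g,\varrho g\rangle\ge(1-\delta)^s\|g\|^2$. Now take $g=\varrho h$.
\end{proof}

\begin{lemma}\label{coer}
If $v$ is close to $\xi$, then
$$Q(h):=\|h\|^2-\int f'(v)h^2\ge\frac\eta{10}\|h\|^2-12\eta\sum_j|\Pi_jh|^2 .$$
\end{lemma}
\begin{proof}
\emph{Step 1.} Suppose that there are at most $n^C$ bubbles and that $v=\omega+\psi$ with $\psi\ge0$ and $\|\psi\|_q\prec1$. In this step $\epsilon$ denotes quantities $\prec1$. By \eqref{over}, $\|\omega^p-\sum U_j^p\|_{q'}$ and $\int(\omega^q-\sum U_j^q)$ are such quantities. The ground state representation (see \cite{FLS}) gives
$$\|\omega k\|^2=\mathcal D_\omega(k)+\int k^2\omega\sum U_j^p,\qquad \mathcal D_\omega(k)=c\iint\omega(x)\omega(y)\frac{|k(x)-k(y)|^2}{|x-y|^{n+2s}} .$$
For $s=1$, $\mathcal D_\omega(k)=c\int\omega^2|\nabla k|^2$. In both cases $\mathcal D_\omega\ge\sum\mathcal D_{U_j}$.

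Let $h=\omega k$ with $\|h\|=1$. Let $k_1$ be the truncation of $k$ at levels $\pm T$, where $T$ is a large constant. Put $k_2=k-k_1$ and $h_i=\omega k_i$. Since $\mathcal D_\omega(k_1,k_2)\ge0$ and $k_1k_2\ge0$, we have $\|h_i\|\le1$ and
$$Q(h_1,h_2)\ge-\eta\int\omega^\eta h_1h_2-\epsilon\ge-2\eta\|h_2\|-\epsilon .$$
On the set $\{|k|>T\}$ the $L^q$ norm of $v$ is at most $2/T$. The H\"older and Sobolev inequalities therefore give
$$Q(h_2)\ge(1-p(2/T)^\eta)\|h_2\|^2\ge\eta(\log T-3)\|h_2\|^2 .$$
Let $a=\sum\int k_1^2dm_j$, and let $b$ be the same sum for the components of $k_1$ of degree $\le1$. Since $\mu_2-1\ge\frac32\eta$, we have $\mathcal D_\omega(k_1)\ge\frac32\eta(a-b)$. Hence
$$Q(h_1)\ge\mathcal D_\omega(k_1)-\eta a-\epsilon\ge\tfrac16\mathcal D_\omega(k_1)+\tfrac\eta4a-2\eta b-\epsilon\ge\tfrac\eta4\|h_1\|^2-2\eta b-\epsilon .$$
Moreover $b\le3\sum|\Pi_jh|^2+3\|h_2\|^2+\epsilon$ and $\|h_1\|\ge1-\|h_2\|$. Adding these estimates and fixing $T$ large, we get $Q(h)\ge\frac\eta8-6\eta\sum|\Pi_jh|^2$.

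\emph{Step 2.} In general, Lemma~\ref{loc}~b) gives $Q(h)\ge\sum Q(\chi_ah)-Cn^{-2}\|h\|^2$. On the support of $\chi_a$, by \eqref{tail}, $|v|$ is bounded by a function as in Step~1. So Step~1 applies to each $\chi_ah$. Finally, $|\chi(x)-\chi(z_j)|\le C\rho_j/R_0$ and Lemma~\ref{loc}~a) give
$$\sum_{a,j}|\Pi_j(\chi_ah)|^2\le2\sum_j|\Pi_jh|^2+n^{20}R_0^{-2}\|h\|^2.\qedhere$$
\end{proof}

\subsection{The projected linear problem}
\begin{proposition}\label{lin}
Let $V$ be an average of potentials $f'(v)$ with $v$ close to $\xi$. The problem
$$h=I(Vh+r)+\sum_jc_j\cdot Z_j,\qquad \langle h,Z_j\rangle=b_j,$$
has a unique solution $(h,c)$, and $\|h\|+|c|_2\lesssim\|Ir\|+|b|_2$. If $\rho=1+|x-x_0|$ and $K$ is fixed, then
$$\|\rho^Kh\|_q+|(\rho(z_j)^Kc_j)|_2\lesssim\|\rho^Kr\|_{q'}+|(\rho(z_j)^Kb_j)|_2 .$$
\end{proposition}
\begin{proof}
Let $\varrho=\min(1+|x-x_0|/R_0,R)^K$, $\varrho_j=\varrho(z_j)$ and $N=\|\varrho h\|$. Let $D$ be the norm of the data with weight $\varrho$. We use the elementary inequality
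\begin{equation}\label{elem}
|f'(a)-f'(b)|\,|b|\le C(|a|+|b|)^\eta\min(|b|,|a-b|).
\end{equation}
With \eqref{over} it gives $\|\rho_j^{K+2}(V-pU_j^\eta)U_j\|_{q'}\prec1$. Testing the equation with $U_j$ and $Z_j$ gives
\begin{align*}
-\eta\langle h,U_j\rangle&=\int(V-pU_j^\eta)U_jh+\int rU_j+\sum_{i\ne j}c_i\cdot\langle Z_i,U_j\rangle,\\
-\gamma c_j&=\int(V-pU_j^\eta)Z_jh+\int rZ_j+\sum_{i\ne j}\langle Z_j,Z_i\rangle c_i .
\end{align*}
By \eqref{over} and Lemma~\ref{loc}~a),
$$a:=|(\varrho_j\Pi_jh)|_2+|(\varrho_jc_j)|_2\lesssim D+e^{-cM}N .$$
As in Step~2 above, $\sum|\Pi_j(\varrho h)|^2\le2a^2+n^{20}R_0^{-2}N^2$. Now test the equation with $\varrho^2h$. Lemmas~\ref{loc}~c) and \ref{coer} give
$$\tfrac\eta{20}N^2\le n^C(D+a)N+a^2 .$$
Hence $N+a\lesssim D$. Letting $R\to\infty$ gives the weighted estimate, and $\varrho=1$ gives the unweighted one. Since $h\mapsto I(Vh)$ is compact, existence follows from the Fredholm alternative.
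\end{proof}

\section{The reduced energy}\label{s3}
We write $g_{ij}=\sqrt{U_iU_j}$ and
$$N_j(u)=f(u)-f(W_j)-f'(W_j)(u-W_j).$$

\subsection{Two bubbles}
Fix an even cut-off $\zeta(t)$, equal to $1$ for $|t|\le L/16$ and to $0$ for $|t|\ge L/8$, with $|\zeta'|\le C/L$.

\begin{lemma}\label{pair}
Let $e=\{1,2\}$ be a bond of length $d$, and let $\sigma=\sigma_1\sigma_2$. There is a function $\phi_e$, equivariant and $C^1$ in $(\xi_1,\xi_2)$, such that with $u_e=W_1+W_2+\phi_e$ and $D_e=f(u_e)-f(W_1)-f(W_2)$:
\begin{itemize}
\item[a)] $\phi_e=I(\zeta D_e)$, $\ |\phi_e|+|\nabla_\xi\phi_e|\lesssim\eps U_o\lesssim g_{12}$, and $|u_e|\ge c\min(1,|t|)\max U_i$.
\item[b)] $-\sigma_i\int N_i(u_e)Z_i=\nabla_{\xi_i}\Phi_\sigma(d)$ for $i=1,2$. Here, with $\Psi(d)=\frac s2c_nd^2e^{-nd^2/8}$,
$$\Phi_\sigma'=(\sigma+o(1))\Psi(d),\qquad \Phi_\sigma''=-(1+o(1))\frac{nL}4\Phi_\sigma',\qquad |\Phi_\sigma'''|\le C(nL)^2|\Phi_\sigma'| .$$
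\end{itemize}
\end{lemma}
\begin{proof}
Take $\sigma_1=1$ and use the coordinates \eqref{cyl}. There $I$ is the convolution with an even kernel $k>0$. The formula for the Riesz potential of a power and Stirling's formula give, for $|\Re\lambda|\le n/4$,
$$\int ke^{\lambda t}dt=\frac{\Gamma(\frac n2+s)}{4^s\Gamma(\frac n2-s)}\prod_\pm\frac{\Gamma(\frac\alpha4\pm\frac\lambda2)}{\Gamma(\frac\alpha4+s\pm\frac\lambda2)}=\big(1+O(\tfrac1n)\big)\Big(1-\frac{4\lambda^2}{n^2}\Big)^{-s}.$$
Let $b=e^{-nL|t|/32}$ and $l=1+\log^+(1/(nL|t|))$. Since $b$ is the minimum of two exponentials, $k*b^j\le(1+sL^2/60)b^j$ for $j=1,2$. The positive measures $e^{\pm nLt/32}k\,dt$ have Fourier transforms $O((1+|\cdot|/n)^{-2s})$. They therefore give mass at most $C(nr)^{s/2}$ to an interval of length $r$, and so $k*(bl)\le Cb\log n$.

We allow complex $d$, with $|\Re d/L-1|\le2M^{-1/2}$ and $|\Im d|\le1/(nL)$. The imaginary part changes $|U_i|$ only by a factor $1+o(1)$. Let $\eps_d=|e^{-nd^2/16}|$, and let $\mathcal B$ be the set of Lipschitz functions with
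$$\phi(-t)=\sigma\phi(t),\qquad |\phi|\le M^{-1/2}\eps_db^2,\qquad |\phi'|\le M^{-1/2}nL\,\eps_db .$$
For $t<0$ we have $|U_2|\le C\eps_de^{-nL|t|/5}$. For $\phi\in\mathcal B$ and $-L/8\le t<0$ we have $\Re(u_e/U_1)\ge c\min(1,nL|t|)$. Thus $f(u_e)=U_1^p(u_e/U_1)^p$ is holomorphic in $d$, and we extend it to $t>0$ by parity. On $|t|\le L/8$ one has $|U_i|^\eta\le1-sL^2/7.5$ and $|U_1^\eta-U_2^\eta|\le CL|t|$. Hence
$$|f'(u_e)|\le1-\frac{sL^2}8,\qquad |D_e|_{\phi=0}|\le\frac Cn\eps_db^2,\qquad |\partial_tD_e-f'(u_e)\phi'|\le CL\eps_d\,bl .$$
Also $|\zeta'D_e|\prec\eps_db$. Since $\log n=o(M^{1/2})$, the map $\phi\mapsto k*(\zeta D_e)$ sends $\mathcal B$ into itself. It is a contraction for the norm $\sup|\phi|/b^2$, and its fixed point $\phi_e$ is holomorphic in $d$.

On the support of $\zeta$ we have $b\le CU_o^p$. So $\zeta D_e$ and its derivatives in $t$ and (by Cauchy's estimate) in $d$ are at most $n^C\eps_dU_o^p$. The same then holds for $\nabla_\xi(\zeta D_e)$. Applying $I$ gives the upper bounds in a). For $t\le-L/8$ we obtain $|U_2|+|\phi_e|\prec|U_1|$, which completes the lower bound.

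By symmetry the vector in b) is tangent to the geodesic $\xi_1\xi_2$, and the two ends give the same function
$$\Phi_\sigma'(d):=c_n\int N_1(u_e)\,\tfrac\alpha2\tanh(t+\tfrac d2)\,U_1\,dt .$$
For $t<0$, $|N_1(u_e)U_1|\le Cn^{-1}\eps_d^2b^4$. For $t>0$,
$$N_1(u_e)=\sigma U_2(U_2^\eta-pU_1^\eta)+O\big(n^{-1}(1+nLt)\eps_db^2\big).$$
The error terms contribute $O(c_n\eps_d^2/n)=O(|\Psi|/M)$. The main term is concentrated at $t\sim n^{-1/2}$, where $U_2^\eta-pU_1^\eta\sim2sdt$. By \eqref{cyl} it equals
$$(\sigma+o(1))\,c_ne^{-nd^2/8}\,\frac{nd}4\int_0^\infty2sdt\,e^{-nt^2/2}\,{\rm d}t=(\sigma+o(1))\Psi(d).$$
This holds uniformly for complex $d$, so Cauchy's estimates give the rest of b).
\end{proof}

\subsection{Many bubbles}
\begin{proposition}\label{red}
For admissible $\xi$ there is a unique $u=u_\xi$ close to $\xi$ such that
\begin{equation}\label{proj}
u=If(u)+\sum c_j\cdot Z_j,\qquad \langle u,Z_j\rangle=0 .
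\end{equation}
The function $u-\sum W_j$ has size $\eps$. The energy $\cE(\xi)=J(u_\xi)$ is $C^2$, is invariant under isometries along admissible paths, and satisfies
\begin{equation}\label{grad}
\nabla_j\cE=-\langle\nabla^2_\xi U_j,u\rangle\,c_j,\qquad |\langle\nabla^2_\xi U_j,u\rangle+\sigma_j\gamma\,{\rm Id}|\prec1 .
\end{equation}
Write $\cE=\sum_{\{i,j\}\text{ bond}}\Phi_{\sigma_i\sigma_j}(d_{ij})+\cR$. For every fixed $K$:
\begin{itemize}
\item[(R1)] $|\nabla_j\cR|\prec w$;
\item[(R2)] $|\nabla_i\nabla_j\cR|\prec w\rho_{ij}^{-K}$;
\item[(R3)] if $\xi'$ is obtained by deleting the bubbles in a set $S\not\ni j$, then $|\nabla_j\cR(\xi)-\nabla_j\cR(\xi')|\prec w\max_{i\in S}\rho_{ij}^{-K}$.
\end{itemize}
\end{proposition}
\begin{proof}
Let
$$W=\sum W_j+\sum_e\phi_e=IF,\qquad F=\sum f(W_j)+\sum_e\zeta_eD_e,$$
where $e$ runs over the bonds. At each $x$, the \emph{leading pair} consists of the two indices with the largest values $U_j(x)$. Let $\cG=\sum_{i<j}g_{ij}$. Let $\cS(x)$ be the same sum, except that the leading pair is omitted if it is a bond $e$ and $|t_e(x)|<L/16$.

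\begin{claim}
$\cG$ has size $\eps$ and $\cS$ has size $\prec\eps$.
\end{claim}
The first assertion, and the second one for the pairs which are not bonds, follow from \eqref{over}. Let $\{1,2\}$ be a bond with midpoint $o$. By \eqref{cyl}, $g_{12}^q\lesssim we^{M\tanh^2t}U_o^q$. So for every set $E$,
\begin{equation}\label{neck}
\int_Eg_{12}^q\lesssim w\,m_o(E)^{1/2}.
\end{equation}
Outside a set of $m_o$-measure $\prec1$ we have $|t|<L/16$ and $\min(U_1,U_2)\ge e^{-M/15}U_o$. Any other $\xi_i$ satisfies
$$2\cosh\tfrac d2\,\cosh d(\xi_i,o)=\cosh d_{1i}+\cosh d_{2i},$$
so $d(\xi_i,o)\ge0.8L$. By Chebyshev's inequality and \eqref{over}, and since $0.8^2/8>1/15$, we get $\sum_im_o\{U_i\ge e^{-M/15}U_o\}\prec1$. Now \eqref{neck} proves the claim.

\smallskip
Put $v(x)=u_e(x)$ if the leading pair at $x$ is a bond $e$. Otherwise put $v(x)=W_k(x)$, where $U_k(x)$ is the largest bubble. A dot will denote the derivative with respect to one $\xi_i$ in a unit direction, with $e$ or $k$ frozen. We have $U_j\le g_{jk}$, and $|D_e|+|\dot D_e|\lesssim\omega^\eta g_e$ by \eqref{elem} and Lemma~\ref{pair}. Therefore
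\begin{equation}\label{ptw}
|W-v|+|\dot W-\dot v|\lesssim\cS,\qquad |F-f(v)|+|\dot F-f'(v)\dot v|\lesssim\omega^\eta\cS .
\end{equation}

\begin{claim}
There is a solution $u=W+\psi$ of \eqref{proj}, where $\psi$ has size $\prec\eps$ and $|c_j|\prec\eps$.
\end{claim}
Let $r=f(W)-F$ and $b_j=-\langle W,Z_j\rangle$. Then $|r|\lesssim\omega^\eta\cS$ by \eqref{ptw}. Also $|b_j|\prec\eps$, by \eqref{over} and the bound $|\phi_e|\lesssim\eps U_o$. For $0\le\tau\le1$ consider
$$\psi=I\big(f(W+\psi)-f(W)+\tau r\big)+\sum c_j\cdot Z_j,\qquad \langle\psi,Z_j\rangle=\tau b_j .$$
As long as $W+\psi$ is close to $\xi$, Proposition~\ref{lin} and the implicit function theorem in $L^q(\rho_1^{10q}dx)$ continue the solution $\psi=0$ of $\tau=0$. The derivative $\partial_\tau\psi$ solves the linear problem with data $(r,b)$. Split the data into pieces centred at the $z_j$ and apply Proposition~\ref{lin} to each piece. This shows that $\partial_\tau\psi$ has size $\prec\eps$ and that $|\partial_\tau c_j|\prec\eps$. So the branch reaches $\tau=1$, and the claim follows.

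Uniqueness follows from Proposition~\ref{lin} applied to a difference. The implicit function theorem, used also in $\cH$, shows that $u_\xi$ is $C^1$ in $\xi$ and locally unique in $\cH$, hence equivariant. Differentiating the constraints gives \eqref{grad}.

\begin{claim}
$\|\rho_i^K\dot\psi\|_q\prec\eps$ and $|\dot c_j|\prec\eps\rho_{ij}^{-K}$.
\end{claim}
Let $\Theta=(\omega+|\psi|)^\eta$ and $\delta=e^{-c'M}$ with $c'$ small. By Lemma~\ref{pair}~a), $|\dot v|\lesssim\delta^{-1}|v|$, except on the strip $|t_e|\le\delta$ of the leading bond, where $|\dot v|\lesssim g_e$. So \eqref{elem} and \eqref{ptw} give
\begin{equation}\label{dot}
|f'(u)\dot W-\dot F|\lesssim\Theta\,\cS_1,\qquad \cS_1=\delta^{-1}(\cS+|\psi|)+\sum_eg_e1_{\{|t_e|\le\delta\}} .
\end{equation}
By \eqref{neck}, $\cS_1$ has size $\prec\eps$. The left side of \eqref{dot} is also $\lesssim\Theta(U_i+\sum_{e\ni i}g_e)$, so it is localized near $z_i$. The function $\dot\psi$ solves the linear problem with $V=f'(u)$. Its source is $f'(u)\dot W-\dot F+c_i\cdot(pU_i^\eta Z_i)^{\displaystyle\cdot}$, and its constraints are $\dot b_j-\langle\psi,\dot Z_j\rangle$. Proposition~\ref{lin} gives the claim.

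\begin{claim}
Let $T_j=N_j(u)-\sum_{e\ni j}N_j(u_e)$. Then $\int(|T_j|+|\dot T_j|)U_j\prec w$.
\end{claim}
Let $\cS_2=\cS_1+|\dot\psi|$ and $\cG_2=\cG+\cS_2$. We show that
\begin{equation}\label{bil}
(|T_j|+|\dot T_j|)\,U_j\lesssim\Theta\,\cG_2\,\cS_2 .
\end{equation}
This suffices, by H\"older's inequality on $\{\rho_j\le100\}$ and by \eqref{tail} outside. Write $k\not\sim j$ if $k\ne j$ and $\{j,k\}$ is not a bond.

Suppose first that $U_j\ge e^{CM^{3/4}}\cG_2$ with $C$ large. Then $U_j$ is the largest bubble, and $u$ and the $u_e$ with $e\ni j$ are within $U_j/2$ of $W_j$. In this range $N_j(W_j+a)$ is smooth and vanishes to second order at $a=0$. We have
$$u-W_j=\sum_{e\ni j}a_e+a_0,\qquad a_e=u_e-W_j,\qquad a_0=\psi+\sum_{k\not\sim j}W_k+\sum_{e\not\ni j}\phi_e,$$
with $|a_e|+|\dot a_e|\lesssim g_e$ and $|a_0|+|\dot a_0|\lesssim\cS_2$. By Taylor's formula,
$$|T_j|+|\dot T_j|\lesssim U_j^{\eta-1}\Big(\sum_{e\ne e'}g_eg_{e'}+\cG_2\cS_2\Big).$$
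At most one bond is leading, so \eqref{bil} holds.

Suppose now that $U_j\lesssim\cG_2$. We use the identity
\begin{align*}
T_j={}&f(u)-F-f'(W_j)\psi-\sum_{e\ni j}(1-\zeta_e)D_e\\
&+\sum_{k\not\sim j}\big(f(W_k)-f'(W_j)W_k\big)+\sum_{e\not\ni j}\big(\zeta_eD_e-f'(W_j)\phi_e\big).
\end{align*}
By \eqref{ptw} and \eqref{dot},
$$|T_j|+|\dot T_j|\lesssim\Theta\Big(\cS_2+\sum_{k\not\sim j}U_k+\sum_{e\not\ni j}g_e\Big).$$
Here $\sum_{k\not\sim j} U_jU_k\le\cS^2$. If $e\not\ni j$ is leading, then $U_j\le\cS$; the other $g_e$ are terms of $\cS$. This gives \eqref{bil} again.

\smallskip
We can now finish. Testing \eqref{proj} with $Z_j$ gives
$$\gamma c_j+\sum_{k\ne j}\langle Z_j,Z_k\rangle c_k=-\int N_j(u)Z_j .$$
The sum over $k$ and its derivative are $\prec w$, by \eqref{over} and Claims~2 and~3. So Claim~4, \eqref{grad} and Lemma~\ref{pair}~b) give (R1), and (R2) without the factor $\rho_{ij}^{-K}$. Claim~3 and \eqref{grad} give $|\nabla_i\nabla_j\cR|\lesssim\rho_{ij}^{-K'}$ for every fixed $K'$. A weighted geometric mean of the two bounds, with $K'$ large, is (R2).

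For (R3), use primes for the objects associated with $\xi'$. Then $\psi-\psi'$ solves the linear problem for $\xi'$, with $V$ the average of $f'$ between $W'+\psi'$ and $W'+\psi$. Its source is
$$f(W+\psi)-f(W'+\psi)-(F-F')+\sum_{i\in S}c_i\cdot pU_i^\eta Z_i,$$
and its constraints are $-\langle W-W',Z_j\rangle$. These data are sums of pieces of weighted norm $\lesssim1$ centred at the $z_i$, $i\in S$. Proposition~\ref{lin} and \eqref{grad} bound the left side of (R3) by a quantity $\lesssim\sum_{i\in S}\rho_{ij}^{-K'}$. Interpolating with (R1) gives (R3).
\end{proof}

\section{Rigid configurations}\label{s4}
\subsection{Cells}
We first build a configuration that acts on three of its bubbles as an elastic triangle with an almost prescribed rest shape.

\begin{proposition}\label{cell}
There is a small $\Lambda_0>0$ with the following property. Fix $A$, let $n$ be large, and let $\Delta\subset\HH$ be a triangle with sides $\Lambda_0+O(n^{-1/4})$. There is a system of at most $C/L$ signed bubbles and bonds, called a \emph{cell}, with three distinguished positive bubbles, called \emph{joints}. For every position of the joints whose side lengths $\Lambda\in\RR^3$ are within $1/n$ of those of $\Delta$, the other bubbles have a position in the plane of the joints, depending smoothly and equivariantly on them, such that:
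\begin{itemize}
\item[a)] Bonds have length $L(1+O(\log n/M))$ and all other distances exceed $1.11L$. The cell lies within distance $3\Lambda_0$ of the joints. Near a joint it consists of two rows of bubbles, perpendicular up to $o(1)$ to the bisector of the triangle.
\item[b)] With the joints fixed, the position is a critical point in $\HH$ of the sum of the bond energies $\Phi_\sigma$. The inverse of the Hessian is $\lesssim1/w$.
\item[c)] The critical value $\Psi(L)E_\Delta(\Lambda)$ satisfies $c\le\nabla^2E_\Delta\le C$ and $|\nabla^3E_\Delta|\le CM^2$. At the side lengths of $\Delta$, $|\nabla E_\Delta|\le n^{-A}$.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{Step 1: cables and struts.} Divide a geodesic segment of length $\Lambda\asymp1$ into an even number $N$ of equal bonds. Take all signs positive (a cable), or alternating with positive ends (a strut). With the ends fixed this is a critical point. Its Hessian splits into a longitudinal and a transversal discrete Dirichlet form. Both are definite, with inverses $\lesssim1/w$. Eliminating the interior bubbles leaves an edge with energy $E_e(\Lambda)=N\Phi_\sigma(\Lambda/N)/\Psi(L)$. By Lemma~\ref{pair}, its force $F_e=E_e'$ is positive for a cable and negative for a strut, and
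$$E_e''=-(1+o(1))\frac{M}{4\Lambda}F_e,\qquad |E_e'''|\le CM^2|F_e| .$$
Changing $N$ by $2$ changes $\log|F_e|$ by $O(ML)$. So any force with modulus between $n^{-A-1}$ and $C$ can be realized up to a factor $1+O(ML)$, with bonds as in a). Note that $M^3L=n^{-3/20}$.

\smallskip
\emph{Step 2: a stressed framework.} In a hyperbolic plane take two concentric regular nonagons of radii $r$ and $2r$, with vertices on the same rays. Join corresponding vertices by spokes. Let $2a(r)$ be the side of the nonagon of radius $r$. The forces
$$F=1\ \text{ on spokes},\qquad F=\frac1{2a'(r)}\ \text{ on inner sides},\qquad F=-\frac1{2a'(2r)}\ \text{ on outer sides}$$
are in equilibrium. All vertices have degree three, so this self-stress is unique up to a factor. For displacements of the vertices define the quadratic forms
$$\mathsf A=\sum F_e\dot\Lambda_e^2/\Lambda_e,\qquad \mathsf B=\sum F_e\nabla^2\Lambda_e .$$
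A \emph{flex} is a displacement within the plane for which all $\dot\Lambda_e=0$. For small $r$ the following hold.

(i) \emph{On displacements within the plane, the kernel of $\mathsf A$ consists of the flexes.} The possible vectors $(\dot\Lambda_e)$ form the hyperplane $\sum F_e\dot\Lambda_e=0$. The form $\mathsf A$ is nondegenerate on it if $\sum F_e\Lambda_e\ne0$. This sum is $9\,[\rho-a(\rho)/a'(\rho)]_{\rho=r}^{2r}$. It is positive, because $(\rho-a/a')'=aa''/a'^2$ and $a$ is strictly convex.

(ii) \emph{On flexes, $\mathsf B\ge0$, and only infinitesimal isometries are null.} The space of flexes has constant dimension and isometries are always null. So it suffices to consider the Euclidean limit. Let $\dot x_j$ and $\dot y_j$ be the inner and outer displacements of a flex. The difference $\dot y_j-\dot x_j$ is orthogonal to the spokes. It preserves the side lengths, because corresponding sides are parallel. Hence it is a rotation, and after subtracting a rotation of the whole framework we have $\dot y_j=\dot x_j$. Then $\mathsf B$ is a positive multiple of $(1-\frac12)\sum|\dot x_{j+1}-\dot x_j|^2$.

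(iii) \emph{In each direction normal to the plane, the kernel of $\mathsf B$ is the three-dimensional space coming from isometries.} Again it suffices to consider the Euclidean limit. Let $\kappa_1,\kappa_2,\kappa_0$ be the values of $F_e/\Lambda_e$ on inner sides, outer sides and spokes. On the Fourier mode $j\in\mathbb Z_9$, with $\mu=2-2\cos(2\pi j/9)$, the form has matrix
$$\begin{pmatrix}\kappa_0+\kappa_1\mu&-\kappa_0\\-\kappa_0&\kappa_0+\kappa_2\mu\end{pmatrix}.$$
Its determinant is a quadratic polynomial in $\mu$. It vanishes for $j=0$ and $j=\pm1$ because of the isometries, hence for no other $j$. The matrix is never zero.

Fix such an $r$, so small that all angles between edges exceed $68^\circ$. They tend to $70^\circ$, $110^\circ$ and $140^\circ$ as $r\to0$. The joints will be the midpoints of every third inner side, and $\Lambda_0$ is their mutual distance. Sliding the joints along their sides changes the three distances by an arbitrary vector of sum zero, to first order, and changing $r$ changes the sum. So, after changes of size $o(1)$, the joints form exactly the triangle $\Delta$.

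We may subdivide edges by finitely many further nodes, among them the joints. This preserves (i). The new transversal displacements are $\mathsf B$-orthogonal to the old displacements, extended along the edges as Jacobi fields. On the new displacements of an edge, $\mathsf B$ is definite with the sign of $F_e$, which is positive on the inner sides.

For small $r$, as in the Euclidean limit, an infinitesimal isometry is uniquely determined by, and can have arbitrary, components along the sides at the three joints. Thus every planar displacement of the joints extends to a flex. Therefore (i) persists when the joints are held fixed. By (ii), $\mathsf B$ is then nondegenerate on flexes. Its critical value among flexes with a given displacement of the joints is positive, unless that displacement is an isometry.

With the joints fixed, $\mathsf B$ is also nondegenerate in the normal directions. Indeed, a null vector produces normal forces at three non-collinear points which annihilate all isometries. These forces vanish, and (iii) applies.

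\smallskip
\emph{Step 3: equilibrium.} Realize the edges as in Step~1. The nodes are then out of equilibrium by $O(ML)$. Within distance $CML$ of this position, the planar Hessian is
$$-\tfrac M4\mathsf A_n+\mathsf B+o(1),$$
where $\mathsf A_n$ is $\mathsf A$ with each coefficient multiplied by $1+o(1)$. The normal Hessian is $\mathsf B+o(1)$. We invert in blocks, separating flexes from a complement. By Step~2, the Hessian with fixed joints has a bounded inverse. The response of the nodes to a displacement of the joints converges to the flex that is critical for $\mathsf B$.

Third derivatives are $O(M^2)$ and $M^3L\to0$. So Newton's method gives an equilibrium within distance $CML$, lying in the plane by symmetry. All assertions now hold, except that we only have $|\nabla E_\Delta|\le CML$.

\smallskip
\emph{Step 4: tuning.} A \emph{chord} is a segment perpendicular to an inner side, at a small signed distance $h\ne0$ from its joint, and ending on the outer side. Consider the limit response to a variation $\dot\Lambda\ne0$ of the triangle. It is produced by nonzero forces at the joints which annihilate all isometries. By Step~2 these forces are not all tangent to the sides. So the normal displacement of some inner side has a corner at its joint, whereas that of the outer side is smooth. The elongation of the chord, as a function of $h$, then has a corner at $h=0$ and does not vanish identically nearby.

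Consequently there are three chords, avoiding any given finite set of chords, whose elongations depend invertibly on $\dot\Lambda$. Move their ends by $O(L)$ to positive bubbles of the cell. Insert cables or struts along them, with forces $\tau_c$ chosen so that
$$\nabla E_\Delta+\sum_c\tau_c\nabla_\Lambda(\text{length of }c)=0 .$$
Omit a chord if $|\tau_c|<n^{-A-1}$. We have $|\tau|\le C|\nabla E_\Delta|\le CML$, so the Hessian changes by $o(1)$ and the equilibrium moves by $O(|\tau|)$. The new gradient is
$$O(ML|\tau|+M^2|\tau|^2+n^{-A-1})=O(n^{-3/20}|\tau|+n^{-A-1}).$$
A bounded number of such rounds gives $|\nabla E_\Delta|\le n^{-A}$. Since $2\sin34^\circ>1.11$, property a) holds.
\end{proof}

\subsection{A rod along a curve}
Let $\mathbf c:[0,2T/n]\to\RR^n$, with $T\in\mathbb N$, be a unit speed curve such that
\begin{equation}\label{curve}
|\mathbf c''|\le1/n,\qquad |\mathbf c(t)-\mathbf c(t')|\ge\tfrac12\min(|t-t'|,|t-t'|^{1/2}).
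\end{equation}

\begin{proposition}\label{rod}
For $n\ge n_0(s)$ there is an admissible configuration containing both signs, with heights in $[\frac12,2]$, whose centres are at Hausdorff distance at most $1$ from $\mathbf c$. It has a distinguished subset of joints, with position $Y^*$. The following hold with a constant $C_n$ independent of $\mathbf c$ and $T$.
\begin{itemize}
\item[a)] For joints $Y$ near $Y^*$, the other bubbles have a position $\xi(Y)$, equivariant and $C^1$ in $Y$, at which $\cE$ is critical with the joints fixed. The corresponding Hessian has an inverse of norm at most $C_n$ on $\ell^2$.
\item[b)] There are coordinates $y$ for $Y$ modulo isometries in which $\widehat\cE=\cE(\xi(Y))$ satisfies
$$\nabla\widehat\cE(y^*)=0,\qquad C_n^{-1}\le\nabla^2\widehat\cE\le C_n\quad\text{for }|y-y^*|_2\le C_n^{-1}T^{-3}.$$
In this ball a) applies, the displacement of every bubble is at most $C_nT^{5/2}|y-y^*|_2$, and $|\nabla_{\xi_j}\widehat\cE|\le C_n|\nabla_y\widehat\cE|_2$ for each joint $j$.
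\end{itemize}
\end{proposition}
\begin{proof}
In this proof the exponents $C$ in the bounds $n^C$ do not depend on $A$. We choose $A$ much larger than all of them, and then $n$ large.

\smallskip
\emph{Step 1: the nominal joints.} Let $o_k=(\mathbf c(k/n),1)$ for $0\le k\le2T$, and define $r_0$ by $\cosh^2r_0=\cosh\Lambda_0$. Layer $k$ consists of the $n+2$ points $\exp_{o_k}(r_0\theta_{k,i})$, $i\in\mathbb Z_{n+2}$, where the $\theta_{k,i}\in S^n\subset\RR^{n+1}$ are the vertices of a regular simplex. We rotate the simplices one after another. By concentration of measure, we can arrange that each $\theta_{k,i}$ has scalar product at most $n^{-1/3}$ in modulus with the vertical, with $\mathbf c'(k/n)$, and with all vectors of the preceding $100n$ layers.

\emph{Module} $a$, for $1\le a\le T$, consists of the layers $2a-2$, $2a-1$, $2a$. Its triangles are those with indices $(i,j,i+j)$. Their sides are $\Lambda_0+O(n^{-1/4})$. Two points in different layers of a module belong to exactly one triangle, and two triangles have at most one common vertex.

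Place a cell on each triangle. We check that the union is admissible, also after moving the joints by less than $1/n$. The counting bound follows from \eqref{curve}. Only cells whose layers differ by at most $100n$ can be near each other. In the hyperboloid model a joint is $\cosh r_0\,o_k+\sinh r_0\,\theta_{k,i}$. For two such cells, the vectors $\theta$ involved are asymptotically orthonormal and orthogonal to the $o_k$ involved.

Hence two cells without a common joint stay a fixed distance apart. If they share a joint $v$, then $d(x,x')\ge c(d(x,v)+d(x',v))$ for points $x,x'$ of the two cells. Near $v$ their rows have the directions $\pm(\theta_2-\theta_3)$ and $\pm(\theta_2'-\theta_3')$, up to $o(1)$, where $\theta_2,\theta_3$ and $\theta_2',\theta_3'$ belong to the other joints. These directions are asymptotically orthogonal. So there are no new bonds, and the new distances exceed $1.4L$.

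Each module is infinitesimally rigid: if all side lengths vary at rate at most $1$, then the velocities differ by at most $n^C$ from an infinitesimal isometry. To see this, note that each layer is a basis of $\RR^{n+1,1}$ with condition number at most $n^C$. So the velocities on the three layers are given by linear maps $A_1,A_2,A_3$. The hypothesis gives $A_i+A_j^*=O(n^C)$ for $i\ne j$, where $*$ is the Lorentz adjoint. Hence the three maps are within $O(n^C)$ of one skew map.

\smallskip
\emph{Step 2: elimination of the other bubbles.} Suppose that cells have been chosen for the first $t$ modules. With the joints fixed, the Hessian of the bond energy is block diagonal over the cells. Its inverse is $\lesssim1/w$, and third derivatives are $\lesssim w$.

By (R1) and (R2), a contraction in the supremum norm gives a unique critical position $\xi(Y)$ at distance $\prec1$ from that of Proposition~\ref{cell}. By (R2) and a Neumann series, the inverse of its Hessian is $\lesssim1/w$ on $\ell^2$ and in the supremum norms with weights $\rho^{\pm K}$. This proves a). Write
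$$\widehat\cE^t(Y)=\Psi(L)\Big(\sum_\Delta E_\Delta+\widehat\cR^t\Big).$$
Then $\widehat\cR^t$ is invariant under isometries and satisfies (R1)--(R3), with $w$ replaced by $1$, for the deletion of final modules. Indeed, (R1) follows from $\nabla\widehat\cE^t=\nabla_Y\cE$. For (R2), the Hessian of $\widehat\cE^t$ is a Schur complement, estimated in the weighted norms. For (R3), subtract the equations for the two critical positions and use the same weighted inverse.

\smallskip
\emph{Step 3: coordinates.} Let $B$ be the linear map of $\RR^{n+1,1}$ that sends a fixed copy of the nominal layer to the actual layer $2a$. The \emph{frame} of this layer is the isometry $g_a=B(B^*B)^{-1/2}$. It is equivariant, with derivatives bounded by $n^C$. Let $y_0$ be the vector of mutual distances in layer $0$. For $a\ge1$, let $y_a$ be the position of the layers $2a-1$ and $2a$ after applying $g_{a-1}^{-1}$. These are coordinates modulo isometries, and we keep $g_0$ fixed.

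The energy of module $a$ depends only on $(y_{a-1},y_a)$. Assume that all joints are within $n^{-A/2}$ of their nominal positions and that the cells were designed for such positions. By Proposition~\ref{cell}~c) and the rigidity in Step~1, the Hessian of $\sum E_\Delta$ in $y$ is block tridiagonal and lies between $n^{-C}$ and $n^C$. By a Neumann series, the blocks of its inverse are bounded by $n^Ce^{-|a-b|/n^C}$.

We claim that
\begin{equation}\label{dec}
|\partial_a(\widehat\cR^t-\widehat\cR^{t-1})|\prec(1+t-a)^{-20},\qquad |\partial_a\partial_b\widehat\cR^t|\prec(1+|a-b|)^{-20}.
\end{equation}
A variation of $y_a$ can be realized in two ways, which differ by an isometry. In the \emph{forward} way the layers $\le2a-2$ are fixed and the layers $>2a$ move rigidly. In the \emph{backward} way the layers $>2a$ are fixed and the layers $\le2a-2$ move rigidly. The norm of a Killing field grows at most like $e^d$. So in both ways the velocities in module $b$ are at most $n^C(1+|a-b|)^2$. By \eqref{curve}, the factors $\rho^{-K}$ absorb any fixed power of $|a-b|$, at the cost of a power of $n$.

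The first estimate in \eqref{dec} follows from (R3) with the backward variation if $a<t$, and from (R1) with the forward variation if $a=t$. For $a<b$, vary $y_a$ backward and $y_b$ forward. The two variations move disjoint sets of joints, and (R2) gives the second estimate.

For $a=b$, write $\partial_a\widehat\cR^t$ with the forward variation and differentiate it with the backward one. This produces terms controlled by (R2), terms in module $a$ controlled by (R1), and a sum of $\nabla_j\widehat\cR^t\cdot X$ over the layers $>2a$. Here $X$ is a Killing field of size $n^C$ at module $a$. By the invariance of $\widehat\cR^t$ and $\widehat\cR^a$, this sum equals
$$-\sum_{j\text{ in layers}\le2a}\nabla_j(\widehat\cR^t-\widehat\cR^a)\cdot X,$$
which is $\prec1$ by (R3). The variable $y_0$ moves only layer $0$ and is treated directly. This proves \eqref{dec}.

\smallskip
\emph{Step 4: adding the modules one at a time.} Errors could accumulate along the rod, so each module is designed to correct those made before. Suppose that we have a critical point of $\widehat\cE^{t-1}$. Put the layers $2t-1$ and $2t$ at their nominal positions. Choose the cells of module $t$ by Proposition~\ref{cell}, for the triangles which these layers form with the \emph{actual} layer $2t-2$. For $t=1$, start from the nominal layer $0$.

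Use the norm $\sup_a(1+t-a)^{10}|y_a|$. By Proposition~\ref{cell}~c) and \eqref{dec}, the gradient of $\widehat\cE^t/\Psi(L)$ at this position has norm at most $n^{C-A}$. By Step~3, the Hessian of $\sum E_\Delta$ has an inverse of norm at most $n^C$. Its third derivatives are at most $n^C$, and the Hessian of $\widehat\cR^t$ is $\prec1$. A contraction therefore gives a critical point of $\widehat\cE^t$, with $y_a$ changed by at most $n^{C-A}(1+t-a)^{-10}$.

In this step the joints of module $b$ move by at most
$$n^{C-A}\sum_{a\le b}(1+b-a)^2(1+t-a)^{-10}\le n^{C-A}\,C(1+t-b)^{-7}.$$
This is summable over $t\ge b$. So every joint stays within $Cn^{C-A}\le\frac12n^{-A/2}$ of its nominal position, at all stages and throughout each contraction. The induction thus continues up to $t=T$.

The Hessian bounds in b) follow from Step~3. The displacement bound follows from the velocity bound there. Finally, moving one joint changes at most two of the $y_a$, which gives the last assertion.
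\end{proof}

\section{The problem in the domain}\label{s5}
From now on $n\ge n_0(s)$ is fixed, and constants may depend on $n$ and $\Omega$. The symbol $o(1)$ refers to a new parameter $\ell\to0$.

\subsection{Proof of Theorem~\ref{main}}
Let $\mathfrak h$ be the space of conformal fields tangent to $\partial\Omega$. Their flows preserve $\Omega$. Let $\mathfrak m$ be a complement of $\mathfrak h$. Since $\Omega$ is not conformally star-shaped, $\max_{\partial\Omega}X\cdot\nu\ge c|X|$ for all $X\in\mathfrak m$. So, for a small fixed $\delta$, we have $e^X\Omega\not\subset\overline\Omega$ whenever $X\in\mathfrak m$ and $|X|=\delta$.

By compactness there is a finite subset of $\Omega$ which each of these maps sends partly outside $\overline\Omega$. Choose a smooth embedded arc in $\Omega$ through its points.

Dilate everything by $1/\ell$, keeping the names $\Omega$ and $e^X$. For small $\ell$ with a suitable integer $T\asymp1/\ell$, the arc satisfies \eqref{curve}. Apply Proposition~\ref{rod}. For $X\in\mathfrak m$ with $|X|\le\delta$ and for $|y-y^*|_2\le\ell^4$, the configuration $e^X\xi(Y(y))$ is admissible. Let $u=u_{X,y}$ be the function given by Proposition~\ref{red}. By \eqref{grad} and Proposition~\ref{rod},
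\begin{equation}\label{ueq}
u=If(u)+\sum_{\rm joints}c_j\cdot Z_j,\qquad |c_j|\le C\ell^4,\qquad J(u)=\widehat\cE(y).
\end{equation}
Define
$$\beta(X,y)=\|(1-P)u\|,\qquad \mathcal A=\{(X,y):\beta\le\ell^4\},\qquad R_1=\min_j{\rm dist}(z_j,\RR^n\setminus\Omega).$$
By the maximum principle, the kernel of $(1-P)I$ is nonnegative and at most
\begin{equation}\label{green}
C\max\{|x-x'|,{\rm dist}(x,\RR^n\setminus\Omega)\}^{-\alpha}.
\end{equation}

\emph{Step 1: $\beta(0,y^*)\le\ell^{10}$.} Here $c_j=0$ and $R_1\ge c/\ell$. Write $f(u)=\sum r_j$ with $\|\rho_j^Kr_j\|_{q'}\le C$. Use \eqref{green} on $B_{R_1/2}(z_j)$ and Sobolev's inequality outside. This gives $\|(1-P)Ir_j\|\le CR_1^{-K}$. There are $O(1/\ell)$ terms, and we take $K=12$.

\smallskip
\emph{Step 2: $R_1\to\infty$ uniformly on $\mathcal A$.} Otherwise, along a sequence, some $z_j$ stays at bounded distance from a unit ball contained in $\RR^n\setminus\Omega$. Translate $z_j$ to the origin. We have $\|\rho_j^{-3}u\|_q\le C$. So, by \eqref{ueq}, a subsequence of the $u$ converges almost everywhere to a solution of $u_\infty=If(u_\infty)$, with $\int|f(u_\infty)|(1+|x|)^{-\alpha}<\infty$.

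The limit is nontrivial, because $\int uU_j^p$ is close to $\pm1$. It vanishes on a ball, because $\|u\|_{L^q(\RR^n\setminus\Omega)}\le\beta$. For $s=1$ this contradicts unique continuation for potentials in $L^{n/2}_{\rm loc}$ \cite{JK}. For $s<1$, apply a Kelvin transform centred in that ball. Then both $u_\infty$ and $(-\Delta)^su_\infty$ are integrable with compact support. So $\widehat{u_\infty}$ and $|\cdot|^{2s}\widehat{u_\infty}$ are both entire, which forces $u_\infty=0$. This is again a contradiction.

In particular, $|X|<\delta$ on $\mathcal A$, since for $|X|=\delta$ some centre lies outside $\Omega$.

\smallskip
\emph{Step 3: on $\mathcal A$, the operators $(1-P)If'(u)$ on $\cH$ and $c\mapsto(1-P)\sum c_j\cdot Z_j$ on $\ell^2$ have norm $o(1)$.} Both have the form $(1-P)Ir$. Split $r$ according to the set $E=\bigcup B_R(z_j)$. By Lemma~\ref{loc}~b),
$$\int_{\RR^n\setminus E}f'(u)h^2\le C\sup_a\|u\|^\eta_{L^q({\rm supp}\chi_a\setminus E)}\|h\|^2 .$$
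The supremum tends to $0$ as $R\to\infty$, uniformly in $\ell$, because $u$ has size $1$. So the part of the first operator coming from outside $E$ is small for large $R$. The same holds for the second operator, by Lemma~\ref{loc}~a).

For fixed $R$, \eqref{green} and Schur's test give
$$\|(1-P)I(r1_E)\|^2\le CR_1^{2-\alpha}\sum_j\|r\|^2_{L^1(B_R(z_j))}.$$
The last sum is at most $C_R\|h\|^2$, respectively $C_R|c|_2^2$, by Lemma~\ref{loc}~a). Step~2 now gives the assertion.

\smallskip
\emph{Step 4: correction of $u$.} With $j$ ranging over the joints only, put
$$\mathcal F(v,c)=\Big(v-PI f(v)-P\sum c_j\cdot Z_j,\ (\langle v,Z_j\rangle)_j\Big),$$
and let $\mathcal F_0$ be the same map without $P$.

The derivative of $\mathcal F_0$ at $u$ has a uniformly bounded inverse. To see this, look for the solution in the form $h+\sum\dot\xi_i\cdot\nabla_iu_\xi$, where $i$ ranges over the bubbles that are not joints. Proposition~\ref{lin} determines $h$, with multipliers at all bubbles. Differentiating \eqref{proj} shows that the second term changes only the multipliers and leaves the constraints at the joints unchanged. By \eqref{grad} and Proposition~\ref{rod}~a), there is a unique $\dot\xi$, bounded in $\ell^2$, which cancels the multipliers away from the joints.

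By Step~3, the derivative of $\mathcal F$ also has a uniformly bounded inverse on $\mathcal A$. It is uniformly H\"older continuous. Using \eqref{ueq} and the adjoints of the operators in Step~3, we find $\mathcal F(Pu,c)=o(\beta)$. So $\mathcal F$ has a locally unique zero $(v,c')$, which depends in a $C^1$ way on the joints, and
$$v\in X_0^s(\Omega),\qquad \|v-Pu\|=o(\beta).$$
Since $v-u$ is orthogonal to the $Z_j$ of the joints, $J'(u)(v-u)=0$. Using Step~3 once more,
$$J(v)=J(u)+\tfrac12J''(u)[(1-P)u]+o(\beta^2)=\widehat\cE(y)+\big(\tfrac12+o(1)\big)\beta^2 .$$

\emph{Step 5: minimization.} Minimize $J(v)$ over the compact set $\mathcal A$. At $(0,y^*)$ its value is at most $\widehat\cE(y^*)+\ell^{20}$. Where $\beta=\ell^4$ or $|y-y^*|_2=\ell^4$, it is at least $\widehat\cE(y^*)+c\ell^8$. The case $|X|=\delta$ does not occur. So the minimum is interior, and $J(v)$ is critical in $(X,y)$.

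As a function of the joints, $J(v)$ is also invariant under the flows of $\mathfrak h$. Hence it is critical with respect to every joint. As in \eqref{grad}, its gradient with respect to $\xi_j$ is $-\langle\nabla^2_\xi U_j,v\rangle c_j'$, and this matrix is invertible. Therefore $c'=0$ and $v=PIf(v)$.

Undoing the dilation, we obtain a solution of $(P)$. For every bubble, $\int vU_j^p$ is close to $\sigma_j$, so $v$ changes sign. By Lemma~\ref{loc}~a), $\|v\|^2\ge c\sum\langle v,U_j\rangle^2\ge c/\ell$. Hence $J(v)=\frac sn\|v\|^2\to\infty$ as $\ell\to0$. \qed

\subsection{Proof of Theorem~\ref{iff} and Corollary~\ref{top}}
In Theorem~\ref{iff}, (3) implies (2) by Theorem~\ref{main}, and (2) trivially implies (1). The implication from (1) to (3) is the classical argument \cite{Po,Re}, which we recall. A solution $u$ belongs to $C^2(\overline\Omega)$. Multiplying the equation by $X\cdot\nabla u+\frac{n-2}{2n}({\rm div}X)u$ gives
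$$\int_{\partial\Omega}|\nabla u|^2\,X\cdot\nu=0$$
for every conformal field $X$. If $X\cdot\nu\ge0$ and $X\cdot\nu\not\equiv0$, then $\nabla u=0$ on an open part of $\partial\Omega$. The extension of $u$ by zero solves the equation across that part, so $u=0$ by unique continuation.

For the corollary we show that a conformally star-shaped domain is contractible. The flow $\varphi_t$ of $-X$ maps $\Omega$ into itself for $t>0$ and strictly decreases its volume. So it cannot return close to the identity, and it is not relatively compact in the M\"obius group. Along a sequence $t_k\to\infty$ it therefore converges to a constant $x_+\in\overline\Omega$, locally uniformly off one point $x_-$.

We have $x_-\notin\Omega$, since otherwise the sets $\varphi_{t_k}(\Omega)$ would exhaust the complement of $x_+$. Thus every compact subset of $\Omega$ can be deformed within $\Omega$ into the intersection of $\Omega$ with a small ball centred at $x_+$. This intersection is contractible. So all homotopy groups of $\Omega$ vanish, and $\Omega$ is contractible. \qed

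\begin{remark}
We have not computed $n_0(s)$, and the method says nothing about low dimensions. For $s<1$ we prove only existence: we do not claim that sign-changing solutions are absent from conformally star-shaped domains. The solutions built here all change sign, so the characterization of the domains with a positive solution is a separate question.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ABC} A. Ambrosetti, H. Brezis, G. Cerami, \emph{Combined effects of concave and convex nonlinearities in some elliptic problems}, J. Funct. Anal. 122 (1994).
\bibitem{AMPW} W. Ao, M. Musso, F. Pacard, J. Wei, \emph{Solutions without any symmetry for semilinear elliptic problems}, J. Funct. Anal. 270 (2016).
\bibitem{BC} A. Bahri, J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988).
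\bibitem{BCSS} B. Barrios, E. Colorado, R. Servadei, F. Soria, \emph{A critical fractional equation with concave-convex power nonlinearities}, arXiv:1306.3190.
\bibitem{Be} W. Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. 138 (1993).
\bibitem{Br} H. Brezis, \emph{Elliptic equations with limiting Sobolev exponents: the impact of topology}, Comm. Pure Appl. Math. 39 (1986).
\bibitem{BN} H. Brezis, L. Nirenberg, \emph{Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents}, Comm. Pure Appl. Math. 36 (1983).
\bibitem{CP} M. Clapp, F. Pacella, \emph{Multiple solutions to the pure critical exponent problem in domains with a hole of arbitrary size}, Math. Z. 259 (2008).
\bibitem{CW} M. Clapp, T. Weth, \emph{Minimal nodal solutions of the pure critical exponent problem on a symmetric domain}, Calc. Var. Partial Differential Equations 21 (2004).
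\bibitem{CoW} R. Connelly, W. Whiteley, \emph{Second-order rigidity and prestress stability for tensegrity frameworks}, SIAM J. Discrete Math. 9 (1996).
\bibitem{Co} J.-M. Coron, \emph{Topologie et cas limite des injections de Sobolev}, C. R. Acad. Sci. Paris 299 (1984).
\bibitem{Da} E. N. Dancer, \emph{A note on an equation with critical exponent}, Bull. London Math. Soc. 20 (1988).
\bibitem{dP} M. del Pino, M. Musso, F. Pacard, A. Pistoia, \emph{Large energy entire solutions for the Yamabe equation}, J. Differential Equations 251 (2011).
\bibitem{Di} W. Y. Ding, \emph{Positive solutions of $\Delta u+u^{(n+2)/(n-2)}=0$ on contractible domains}, J. Partial Differential Equations 2 (1989).
\bibitem{DEFFL} J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank, M. Loss, \emph{Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence}, Camb. J. Math. 13 (2025).
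\bibitem{FW} M. M. Fall, T. Weth, \emph{Nonexistence results for a class of fractional elliptic boundary value problems}, J. Funct. Anal. 263 (2012).
\bibitem{FLS} R. L. Frank, E. H. Lieb, R. Seiringer, \emph{Hardy--Lieb--Thirring inequalities for fractional Schr\"odinger operators}, J. Amer. Math. Soc. 21 (2008).
\bibitem{GMP} Y. Ge, M. Musso, A. Pistoia, \emph{Sign changing tower of bubbles for an elliptic problem at the critical exponent in pierced non-symmetric domains}, Comm. Partial Differential Equations 35 (2010).
\bibitem{HS} V. Hern\'andez-Santamar\'ia, A. Salda\~na, \emph{Existence and convergence of solutions to fractional pure critical exponent problems}, arXiv:2102.08546.
\bibitem{JK} D. Jerison, C. E. Kenig, \emph{Unique continuation and absence of positive eigenvalues for Schr\"odinger operators}, Ann. of Math. 121 (1985).
\bibitem{KW} J. Kazdan, F. Warner, \emph{Remarks on some quasilinear elliptic equations}, Comm. Pure Appl. Math. 28 (1975).
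\bibitem{Li} E. H. Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. 118 (1983).
\bibitem{MSS} S. Mosconi, N. Shioji, M. Squassina, \emph{Nonlocal problems at critical growth in contractible domains}, arXiv:1504.00551.
\bibitem{MPW} M. Musso, F. Pacard, J. Wei, \emph{Finite-energy sign-changing solutions with dihedral symmetry for the stationary nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 14 (2012).
\bibitem{Pa} D. Passaseo, \emph{Multiplicity of positive solutions of nonlinear elliptic equations with critical Sobolev exponent in some contractible domains}, Manuscripta Math. 65 (1989).
\bibitem{Po} S. I. Pohozaev, \emph{Eigenfunctions of the equation $\Delta u+\lambda f(u)=0$}, Soviet Math. Dokl. 6 (1965).
\bibitem{Re} W. Reichel, \emph{Uniqueness theorems for variational problems by the method of transformation groups}, Lecture Notes in Math. 1841, Springer, 2004.
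\bibitem{RS} X. Ros-Oton, J. Serra, \emph{The Pohozaev identity for the fractional Laplacian}, Arch. Ration. Mech. Anal. 213 (2014).
\bibitem{SSS} S. Secchi, N. Shioji, M. Squassina, \emph{Coron problem for fractional equations}, Differential Integral Equations 28 (2015).
\end{thebibliography}

\end{document}
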